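\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbf M}
\newcommand{\ex}{\mathbf e}
\newcommand{\ek}{\mathfrak e}
\newcommand{\xx}{\mathsf x}
\newcommand{\yy}{\mathsf y}
\newcommand{\om}{\omega}
\newcommand{\omb}{\boldsymbol\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dk}{\mathcal D}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Hk}{\mathcal H}
\newcommand{\ld}{\underline d}
\newcommand{\ar}{\operatorname{ar}}

\begin{document}

\title[The sharp H\"older exponent for translation flows]{The Sharp H\"older Exponent and the Multifractal Spectrum of Translation Flows}
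\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic translation flow of genus $g\ge2$, the spectral measures of Lipschitz functions are known to be H\"older continuous away from zero. We determine the best exponent, in every stratum. It equals $2-2\inf_{q>0}(1+L(q))/q$, where $L(q)$ is the growth rate of the $q$-th moment of the spectral cocycle. It is at most $1-1/(\theta_1+\dots+\theta_g)$, where the $\theta_i$ are the Kontsevich--Zorich exponents; in $\Hk(2)$ this bound is $1/4$. For a generic Lipschitz function, we also show that the increasing branch of the multifractal spectrum is given by the Legendre transform of $L$. The proof uses a map of the surface to its Jacobian torus and a multiscale projection argument.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local behaviour of spectral measures}
Let $\omb$ be an abelian differential of area one on a compact surface $M$ of genus $g\ge2$, and let $h_t$ be its vertical flow. Write $\ex(t)=e^{2\pi it}$. The spectral measure of $f\in L^2(M)$ is defined by $\langle f\circ h_t,f\rangle=\int\ex(\om t)\,d\sigma_f(\om)$. Avila and Forni \cite{AF} proved that almost every such flow is weakly mixing, so that $\sigma_f$ has no atoms outside the origin.

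Sinai asked for the local asymptotics of $\sigma_f$. The first estimate is due to Bufetov and Solomyak \cite{BS18}: almost everywhere in the stratum $\Hk(2)$,
\begin{equation}\label{holder}
\sigma_f([\om-r,\om+r])\le C\|f\|_L^2\,r^\gamma
\end{equation}
for Lipschitz $f$, locally uniformly in $\om\ne0$. Forni \cite{F22} and Bufetov--Solomyak \cite{BS21} extended this to all strata, and Avila, Forni and Safaee \cite{AFS} to interval exchanges of non-rotation class. These theorems provide some $\gamma>0$. The first half of the following problem was raised in \cite{BS18}.

\medskip
{\bf Problem.} {\it What is the sharp exponent in \eqref{holder}? Which local exponents occur, and on how large a set of frequencies?}

\subsection{Formulation of the main results}
Fix a connected component $\Hk$ of a stratum, with its Masur--Veech measure. Let $1=\theta_1>\theta_2\ge\dots\ge\theta_g>0$ be the positive Kontsevich--Zorich exponents \cite{F02}, and put $\Theta=\theta_1+\dots+\theta_g$.

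The $n$-th step of renormalization cuts $M$ into rectangles, whose largest height we denote by $R_n$. A rectangle $b$ of level $n$ crosses a rectangle $a$ of level $0$ many times. To a crossing $\ek$ we attach the homology class $v(\ek)$ of the orbit segment that precedes it. For $\eta\in\T=H^1(M,\R)/H^1(M,\Z)$, let $\M_{0,n}(\eta)$ be the matrix with $(b,a)$ entry $\sum_\ek\ex(-\eta(v(\ek)))$. These are the matrix products of \cite{BS18}, which form the spectral cocycle of \cite{BS20}; details are in Section 2. We show in Section 3 that
\begin{equation}\label{defL}
L(q)=\lim_{n\to\infty}\frac{1}{\log R_n}\log\int_\T\|\M_{0,n}(\eta)\|^q\,d\eta,\qquad q\ge0,
\end{equation}
exists and is the same for almost all surfaces. The function $L$ is convex, $L(0)=0$ and $L(2)=1$. Define
\[
\gamma_*=2-2\inf_{q>0}\frac{1+L(q)}q,\qquad s_*=2-2L'(0+)\ge1,
\]
\[
\Dk(s)=\inf_{q\ge0}\Bigl(1+L(q)-q\bigl(1-\tfrac s2\bigr)\Bigr).
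\]
Below, ``residual'' refers to the Banach space of Lipschitz functions on $M$, with its norm $\|\cdot\|_L$.

\begin{theorem}\label{thmA}
For almost every $(M,\omb)\in\Hk$ and every compact interval $J\not\ni0$ the following holds.
\begin{enumerate}
\item[(i)] If $\gamma<\gamma_*$, there is $C$ such that \eqref{holder} holds for all Lipschitz $f$, all $\om\in J$ and all $r\in(0,1)$.
\item[(ii)] For a residual set of $f$, the estimate \eqref{holder} fails on $J$ for every $\gamma>\gamma_*$ and every $C$.
\end{enumerate}
Moreover, $0<\gamma_*\le1-1/\Theta$.
\end{theorem}

Since $\theta_2=1/3$ in $\Hk(2)$ and $\theta_2=1/2$ in $\Hk(1,1)$ \cite{Ba}, we get $\gamma_*\le1/4$ and $\gamma_*\le1/3$ in these two strata.

The second theorem concerns the lower local dimension
\[
\ld(f,\om)=\liminf_{r\to0}\frac{\log\sigma_f([\om-r,\om+r])}{\log r}.
\]

\begin{theorem}\label{thmB}
For almost every $(M,\omb)\in\Hk$ the following holds.
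\begin{enumerate}
\item[(i)] For every Lipschitz $f$ and every $s\ge\gamma_*$, we have $\dim_H\{\om\ne0:\ld(f,\om)\le s\}\le\Dk(s)$.
\item[(ii)] For a residual set of $f$, for every interval $J$ and every $s\in[\gamma_*,s_*)$, the set $\{\om\in J:\ld(f,\om)=s\}$ is nonempty and has Hausdorff dimension $\Dk(s)$.
\end{enumerate}
\end{theorem}

In particular, every number in $[1-1/\Theta,1)$ is a lower local dimension at a dense set of frequencies.

\begin{corollary}\label{corC}
Let $f$ belong to the residual set of Theorem \ref{thmB}, and divide a compact interval $J\not\ni0$ into intervals $J'$ of equal length $r$. Let $q_c\ge2$ minimize $(1+L(q))/q$. Then
\[
\tau(p):=\liminf_{r\to0}\frac{\log\sum_{J'}\sigma_f(J')^p}{\log r}=
\begin{cases}2p-1-L(2p),&0<2p\le q_c,\\ p\gamma_*,&2p\ge q_c.\end{cases}
\]
\end{corollary}

Let $f_J$ be the spectral projection of $f$ to $J$. For $p=2$ and $r=1/R$, the sum above is comparable to $R^{-1}\int_0^R|\langle f_J\circ h_t,f_J\rangle|^2dt$. Thus $\tau(2)$ is the sharp rate of weak mixing in a frequency window.

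We do not compute $L$ in closed form, and we do not treat local dimensions $s\ge s_*$.

Section 2 sets up the notation. The upper bounds, which need only a first moment, are proved in Section 3. Sections 4 and 5 produce many points of $\T$ at which the matrix products grow at a prescribed rate. Section 6 shows that the line of frequencies meets such points as often as one would expect. The proofs are completed in Section 7.

\subsection{General remarks}
A frequency $\om$ corresponds to the point $\om[\Im\omb]$ of $\T$. The Erd\H os--Kahane argument of \cite{BS18,BS21} shows that, under renormalization, every point of this line other than $\om=0$ spends a positive fraction of time away from the origin. This gives a power saving, but does not identify it. In \cite{BS20} the local dimension is expressed through a pointwise Lyapunov exponent. Rajabzadeh and Safaee \cite{RS} proved that the exponent with respect to Haar measure is positive. The sharp H\"older exponent is decided by exceptional frequencies, so we need the large deviations of the cocycle along a single line in a torus of dimension $2g$.

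The answer has the form familiar from branching random walks and multiplicative cascades \cite{Bi,KP}. Multifractal formulas for scalar Riesz products are proved in \cite{Fan,BGKS}. For matrix products they usually rest on an irreducibility assumption, as in Feng \cite{Fe}. Our substitute for irreducibility is a non-stationary version of the map of Franks \cite{Fr}, which was studied for pseudo-Anosov homeomorphisms by Fathi \cite{Fa} and by Barge and Kellendonk. Its coordinates are the H\"older cocycles of Bufetov \cite{Bu}. Section 6 adapts two ideas from fractal geometry: the repeated use of Marstrand's argument for self-affine measures \cite{Bar,FK}, and the local linearization of nonlinear projections \cite{HS}.

\section{Preliminaries}

\subsection{Zippered rectangles and renormalization}
See \cite{V,Vi,AGY} for the material of this subsection. Take a Rauzy class for $\Hk$, on $d$ letters, and a loop of length $p_0$ in the Rauzy graph whose matrix is positive. Let $\Omega$ be the set of zippered rectangles of unit area and unit base whose two-sided Rauzy--Veech expansion has this loop just before and just after time zero. The first return map $\mathcal R$ of the Teichm\"uller flow to $\Omega$ is invertible, and ergodic for the induced probability measure $\PP$. The Teichm\"uller flow only rescales the time of $h_t$, so it suffices to work with $\PP$-almost every point of $\Omega$.

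Such a point gives a surface $M$ with nested horizontal intervals $I^{(n)}$, $n\in\Z$, which have a common left endpoint. For each $n$, the surface is a union of $d$ rectangles $R_a^{(n)}$ over $I^{(n)}$, with widths $\lambda^{(n)}_a$ and heights $h_a^{(n)}$. We have $h^{(n+1)}=A_nh^{(n)}$, where $\log\|A_0\|$ is integrable and any product of $p_0$ consecutive matrices $A_n$ is positive.

Put $H=H_1(M,\R)$ and $H^*=H^1(M,\R)$, with integer lattices $H_\Z$ and $H^*_\Z$. Let $\xx=[\Re\omb]$ and $\yy=[\Im\omb]$. Going up through $R^{(n)}_a$ and returning along $I^{(n)}$ defines a class $c_a^{(n)}$. These $d$ classes generate $H_\Z$. For $\eta\in H^*$ set
\[
|\eta|_n=\max_a|\eta(c_a^{(n)})|,\qquad |\eta|_{m,n}=\max_{m\le j\le n}|\eta|_j .
\]
The dual norms on $H$ are denoted in the same way. The coordinates $\eta(c^{(n)}_a)$ identify $(H^*,H^*_\Z,|\cdot|_n)$ with a model independent of $n$. The functional $\ar(\eta)=\sum_a\lambda_a^{(n)}\eta(c_a^{(n)})$ does not depend on $n$, and $\ar(\yy)=1$.

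Let $\log\beta$ be the top Lyapunov exponent of $(A_n)$. Throughout, $N\to\infty$, and $X\lesssim Y$ means $X\le\beta^{o(N)}Y$ uniformly over levels of size $O(N)$. The term $o(N)$ may depend on the surface and on fixed parameters. We write $\approx$ for a two-sided bound. Almost surely
\[
\|A_n\|\lesssim1,\qquad h^{(n)}_a\approx\beta^n,\qquad\lambda^{(n)}_a\approx\beta^{-n}.
\]

By the Oseledets theorem, $H^*$ has a basis $(\xi_i)$ with $|\sum t_i\xi_i|_n\approx\max|t_i|\beta^{\theta_in}$, where $\theta_{2g+1-i}=-\theta_i$. Hence the unit ball of $|\cdot|_{m,n}$ has volume $\approx\beta^{-\Theta(n-m)}$. Write $\eta=\eta^u+\eta^s$ for the unstable and stable parts, so that $\yy=\yy^u$ and $\xx=\xx^s$. Split $v\in H$ dually, by $\eta(v^u)=\eta^u(v)$. With $\theta=\theta_g$, for $i\le j$,
\begin{equation}\label{hyp}
\begin{aligned}
|\eta^u|_i&\lesssim\beta^{-\theta(j-i)}|\eta|_j,&|\eta^s|_j&\lesssim\beta^{-\theta(j-i)}|\eta|_i,\\
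|v^u|_j&\lesssim\beta^{-\theta(j-i)}|v|_i,&|v^s|_i&\lesssim\beta^{-\theta(j-i)}|v|_j.
\end{aligned}
\end{equation}

Let $\Fk_n$ be the $\sigma$-algebra generated by the normalized widths at level $n$. It determines all later steps of the induction. Put $\widehat\yy_n=\yy/|\yy|_n$. If $F\ge0$ is a function on $H^*$ which, in the coordinates of level $n$, is determined by $\Fk_n$, then for $B>1$
\begin{equation}\label{density}
\mathbb E\Bigl[\int_{B^{-1}\le|\om|\le B}F(\om\widehat\yy_n)\,d\om\Bigm|\Fk_n\Bigr]\le C_B\int_{|\eta|_n\le B}F(\eta)\,d\eta .
\end{equation}
Indeed, given the widths, the suspension datum is distributed as the radial projection of Lebesgue measure on the part of a fixed convex cone where the area is at most one. This body is bounded and contains a fixed ball, uniformly on $\Omega$. The class $\yy$ is the image of the datum under a linear surjection onto $H^*$. Note also that $|\yy|_0$ is bounded above and below on $\Omega$.

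\subsection{Paths and matrix products}
For $m\le n$, a \emph{path} from $(m,a)$ to $(n,b)$ is a crossing of $R^{(m)}_a$ by $R_b^{(n)}$. It occupies a rectangle of width $\lambda_b^{(n)}$ and height $h_a^{(m)}$. It is a concatenation of edges $\ek_j$, $m\le j<n$, where $\ek_j$ joins levels $j$ and $j+1$.

Let $v(\ek)\in H_\Z$ be the sum of the classes $c^{(m)}$ over the earlier crossings of level $m$ by $R^{(n)}_b$. Then $v(\ek)=\sum_jv(\ek_j)$ and $|v(\ek_j)|_j\lesssim1$, so $|v(\ek)|_{m,n}\lesssim1$. The crossing starts at height $\yy(v(\ek))$ in $R_b^{(n)}$. Its base is the base of $R_b^{(n)}$ shifted along $I^{(m)}$ by $-\xx(v(\ek))$. Define
\[
\M_{m,n}(\eta)(b,a)=\sum_{\ek:(m,a)\to(n,b)}\ex(-\eta(v(\ek))).
\]
We have $\M_{m,n}=\M_{l,n}\M_{m,l}$. One Rauzy step gives a triangular matrix whose diagonal entries have modulus one. Therefore $1\le\|\M_{m,n}(\eta)\|\lesssim\beta^{n-m}$.

A \emph{bump with margin $r$} for an interval is a smooth unimodal function $\psi$ with values in $[0,1]$, supported in the interior of the interval, equal to $1$ at distance more than $r$ from the endpoints, and satisfying $|\psi^{(k)}|\le C_kr^{-k}$.

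\begin{lemma}\label{smooth}
Mark a point in the closed rectangle of each path $\ek$ from $(m,a)$ to $(n,b)$. Let $x_\ek$ be its abscissa in $R_a^{(m)}$ and $y_\ek$ its height in $R^{(n)}_b$. Let $m\le j\le n$. If $\psi$ is a bump with margin $\beta^j$ for $[0,h^{(n)}_b]$, then
\[
\Bigl|\sum_\ek\psi(y_\ek)\ex(-\eta(v(\ek)))-\M_{m,n}(\eta)(b,a)\Bigr|\lesssim\max_{m\le i\le j}\|\M_{m,i}(\eta)\|.
\]
If $\psi$ is a bump with margin $\beta^{-j}$ for the base of $R^{(m)}_a$, then the same holds with $\psi(x_\ek)$ on the left and $\max_{j\le i\le n}\|\M_{i,n}(\eta)\|$ on the right.
\end{lemma}

\begin{proof}
On each margin, $1-\psi$ is an average of indicators of intervals. So it suffices to bound the sum over the paths marked in a subinterval of a margin.

The crossings of level $i$, $m\le i\le n$, give nested partitions of $[0,h_b^{(n)}]$, in which each piece has $\lesssim1$ immediate subpieces. Our paths therefore split into $\lesssim1$ complete pieces of each level $i\le j$. The sum over a complete piece is an entry of $\M_{m,i}(\eta)$ times a number of modulus one.

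For the second statement, use the nested partitions of the base of $R_a^{(m)}$ by the paths from $(m,a)$ to level $i$.
\end{proof}

\subsection{Spectral measures and twisted Birkhoff integrals}
Put $S_R^p(f,\om)=\int_0^R\ex(-\om t)f(h_tp)\,dt$. Then
\begin{equation}\label{fejer}
\int_M|S^p_R(f,\om)|^2dp=\int\frac{\sin^2\pi R(\om'-\om)}{\pi^2(\om'-\om)^2}\,d\sigma_f(\om').
\end{equation}
The following estimate is of the kind used in \cite{BS18}.

\begin{lemma}\label{birk}
Uniformly in $p$, $\om$ and $R\le\beta^n$,
\[
|S_R^p(f,\om)|\lesssim\|f\|_L\max_{0\le i\le j\le n}\|\M_{i,j}(\om\yy)\|.
\]
\end{lemma}

\begin{proof}
Let $f_i$ be obtained by averaging $f$ over the horizontal segments of the rectangles of level $i$, and let $f_{-1}=0$. The function $f-f_n$ contributes $\lesssim\|f\|_L$.

The function $f_i-f_{i-1}$ is $\lesssim\beta^{-i}\|f\|_L$, and depends only on the height in each rectangle of level $i$. Split the orbit into two ends of length $\lesssim\beta^i$ and $\lesssim1$ complete crossings of each level $j\in[i,n]$. Up to a phase, the integral over such a crossing is a coordinate of $\M_{i,j}(\om\yy)$ applied to a vector of size $\lesssim\|f\|_L$.
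\end{proof}

\section{Moments of the matrix products and upper bounds}

\subsection{Cells}
An \emph{$[m,n]$-cell} is a maximal subset of $H^*$ on which all the integer parts $\lfloor\eta(c_a^{(j)})\rfloor$, $m\le j\le n$, are constant. Cells have diameter at most $1$ for $|\cdot|_{m,n}$. A ball of radius $\rho\ge1$ meets $O(\rho N)$ of the defining hyperplanes, and hence $\lesssim\rho^{2g}$ cells. Unless stated otherwise, we count cells modulo $H_\Z^*$. For $F\ge0$ on $\T$, put
\[
[F]_{m,n}=\beta^{-\Theta(n-m)}\sum_{[m,n]\text{-cells }Q}\ \sup_QF .
\]
An $[m,n]$-cell is determined by the $[m,l]$-cell and the $[l,n]$-cell that contain it, since each of them has a unique lift inside a given lift of their $[l,l]$-cell. Thus
\begin{equation}\label{prod}
\int_\T F\lesssim[F]_{m,n},\qquad [FG]_{m,n}\le[F]_{m,l}[G]_{l,n}.
\end{equation}
Replacing $F$ by its supremum over unit balls of $|\cdot|_{m,n}$ multiplies $[F]_{m,n}$ by a factor $\lesssim1$.

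A trigonometric polynomial $F$ has \emph{type} $(m,n,D)$, where $D\ge1$, if its frequencies satisfy $|v|_{m,n}\le D$. It then obeys the Plancherel--P\'olya inequality: for all $q,A>0$,
\begin{equation}\label{PP}
|F(\eta)|^q\le\frac{C_{q,A}}{\operatorname{vol}\{D|u|_{m,n}\le1\}}\int_{H^*}\frac{|F(\eta+u)|^q\,du}{(1+D|u|_{m,n})^A}.
\end{equation}
For $q=1$ the same bound holds for $|\nabla F(\eta)|/D$, with the gradient measured in the norm $|\cdot|_{m,n}$. To see this, replace the norm by a comparable Euclidean one and use a Schwartz reproducing kernel. H\"older's inequality then gives the case $q>1$. For $q<1$, apply the case $q=1$ to $\sup_u|F(\eta+u)|(1+D|u|_{m,n})^{-A/q}$ and cancel its $(1-q)$-th power.

Summing \eqref{PP} over cells gives
\begin{equation}\label{band}
[\,|F|^q]_{m,n}\lesssim D^{2g}\int_\T|F|^q .
\end{equation}

\subsection{The function $L$}
\begin{prop}\label{propL}
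There is a convex function $L$ such that, almost surely, for all $q\ge0$ and $0\le m\le n$,
\begin{equation}\label{moments}
\int_\T\|\M_{m,n}\|^q\approx\bigl[\|\M_{m,n}\|^q\bigr]_{m,n}\approx\beta^{(n-m)L(q)}.
\end{equation}
We have $L(0)=0$, $L(2)=1$, $0\le L'\le1$ and $L(q)\ge q-\Theta$.
\end{prop}

\begin{proof}
The first comparison follows from \eqref{prod} and \eqref{band}. The logarithm $a(m,n)$ of the middle term is stationary and subadditive. Also $|a(0,1)|\le C(1+\log\|A_0\|)$, so Kingman's theorem gives \eqref{moments} for $m=0$.

For general $m$, the lower bound follows from $a(m,n)\ge a(0,n)-a(0,m)$. For the upper bound, use $a(m,n)\le k^{-1}\sum_{j=m}^{n-k}a(j,j+k)+o(N)$, apply the ergodic theorem, and let $k\to\infty$.

The bounds $1\le\|\M_{m,n}\|\lesssim\beta^{n-m}$ let us pass from rational $q$ to all $q$, and give $0\le L'\le1$. Convexity is H\"older's inequality, and $L(2)=1$ is Parseval's identity. The cell of $\eta=0$ gives $L(q)\ge q-\Theta$.
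\end{proof}

This proves \eqref{defL}. Rajabzadeh and Safaee \cite{RS} showed that for $g\ge2$ the top Lyapunov exponent of $\M$ with respect to $\PP\times\text{Haar}$ is positive. By Jensen's inequality, $L'(0+)>0$.

Put
\[
L^*(\alpha)=\sup_{q\ge0}(q\alpha-L(q)),\qquad\text{so that}\qquad\Dk(s)=1-L^*(1-s/2).
\]
The function $L^*$ is continuous on $[0,1)$. It vanishes up to $L'(0+)$ and is strictly increasing afterwards. Also $L^*(1)\ge1$, and $L^*(\alpha)<1$ whenever $\alpha<1-\gamma_*/2$.

\subsection{The upper bound}
\begin{prop}\label{upper}
Almost surely, for every $q>0$ and every compact interval $J\not\ni0$ divided into intervals $J'$ of length between $\beta^{-N-1}$ and $\beta^{-N}$,
\[
\sum_{J'}\ \sup_{\|f\|_L\le1}\sigma_f(J')^{q/2}\lesssim\beta^{N(1+L(q)-q)}.
\]
\end{prop}

\begin{proof}
By \eqref{density} at level $0$, Markov's inequality and the Borel--Cantelli lemma, for large $N$ and all $0\le i\le j\le N$,
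\[
\int_J\|\M_{i,j}(\om\yy)\|^qd\om\le N^4\int_\T\|\M_{i,j}\|^q\lesssim\beta^{NL(q)}.
\]
It suffices to know this for countably many $J$ and $q$. By \eqref{fejer} with $R=\beta^N/2$ and Lemma \ref{birk}, for every $\om\in J'$,
\[
\sigma_f(J')\lesssim\beta^{-2N}\|f\|_L^2\max_{i\le j\le N}\|\M_{i,j}(\om\yy)\|^2.
\]
Raise this to the power $q/2$, average over $\om\in J'$, and sum over $J'$.
\end{proof}

\section{A map to the Jacobian torus}

To bound a matrix product from below, we need to isolate the paths through one rectangle by a Fourier multiplier. For a bi-infinite path $\ek$, put
\[
\Psi_l(\ek)=\sum_{j<l}v(\ek_j)^u-\sum_{j\ge l}v(\ek_j)^s\in H.
\]
By \eqref{hyp}, this is a continuous function on the compact space of paths. Since $\Psi_{l+1}-\Psi_l=v(\ek_l)$, its class $\Psi(\ek)\in H/H_\Z$ does not depend on $l$.

The path determines a point of $M$. Its abscissa and height in the rectangle of level $l$ are $\xx(\Psi_l(\ek))$ and $\yy(\Psi_l(\ek))$. Almost every point comes from exactly one path, so $\Psi$ is also a measurable function on $M$.

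\begin{lemma}\label{sep}
Almost surely there are a path $\ek_*$ from level $-k$ to level $k$ through some vertex $(0,a)$, a point $z\in H$ and a rational $\delta>0$ such that:
\begin{enumerate}
\item[(i)] $|\Psi_0(\ek)-z|_0\le\delta$ for every $\ek$ extending $\ek_*$;
\item[(ii)] if $c\in H_\Z$ and $|\Psi_0(\ek)-z-c|_0\le2\delta$, then $c=0$ and $\ek$ passes through $(0,a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\ek'$ a \emph{partner} of $\ek$ if $\Psi_0(\ek')=\Psi_0(\ek)+c$ with $c\in H_\Z$, and either $c\ne0$ or the two paths have different vertices at level $0$. By compactness, it suffices to find one path without a partner. We may assume that $\omb$ has no zero period on $H_\Z\setminus\{0\}$.

Suppose that every path has a partner. There are finitely many choices for $c$ and for the vertex of $\ek'$, and each choice defines a closed set of paths $\ek$. One of these sets contains a cylinder. It follows that the set $Z$ of pairs of distinct regular points $(p,p')$ such that
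\[
\Psi(p+u)=\Psi(p'+u)\quad\text{for almost all small }u\in\R^2
\]
is nonempty. Pairs of regular points are foliated by simultaneous translations, and $Z$ is open in the leaves. It has finite total area, because $p$, $c$ and the vertex of $\ek'$ determine $p'$.

Let $Z_r$ be the area of the set of pairs whose horizontal leaf segment of radius $r$ lies in $Z$. The map $\mathcal R$ does not change $\Psi$; it preserves area and stretches horizontal segments. Thus $Z_r\circ\mathcal R^n=Z_{r_n}$ with $r_n\downarrow0$. In particular $Z_r\circ\mathcal R\ge Z_r$, and the invariance of $\PP$ forces equality almost surely. Letting $n\to\infty$, we find that $Z_r$ is the whole area of $Z$, for every $r$. The same argument with $\mathcal R^{-1}$ applies to vertical segments. Hence $Z$ has full measure in each leaf that it meets.

So some leaf other than the diagonal has finite area. Locally, its metric completion $X$ is a component of the fibre product of two branched covers of a disc. Balls of a fixed radius in $X$ project onto balls in $M$, so their areas are bounded below. Thus $X$ is a compact Riemann surface. It carries two distinct holomorphic maps $\pi_1,\pi_2:X\to M$ with $\pi_1^*\omb=\pi_2^*\omb$.

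By our assumption on periods, $\pi_1$ and $\pi_2$ induce the same map on homology. Their compositions with the Abel--Jacobi embedding of $M$ then differ by a nonzero translation. This translation preserves the image of $M$, and defines an automorphism of $M$ which has no fixed point and acts trivially on homology. Its Lefschetz number is $2-2g\ne0$, a contradiction.
\end{proof}

\section{Points with prescribed growth}

A \emph{profile} is a continuous piecewise linear function $\phi$ on an interval $[t_0,t_1]\subset[0,\infty)$, each of whose slopes has the form $L'(q)$, where $q>0$ is a point of differentiability of $L$. In particular the slopes are positive. Its \emph{cost} is $L^*(\phi)=\int L^*(\phi'(t))\,dt$.

Put $m=\lfloor t_0N\rfloor$, $n=\lfloor t_1N\rfloor$ and $\phi(i,j)=N(\phi(j/N)-\phi(i/N))$, extending $\phi$ linearly where needed. We call $\eta$ \emph{$\eps$-regular} if
\[
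\|\M_{m,n}(\eta)\|\ge\beta^{\phi(m,n)-\eps N}
\]
and, whenever $m\le i\le j\le n$ and $|u|_{i,j}\le\beta^{-\eps N}$,
\[
\|\M_{i,j}(\eta+u)\|\le\beta^{\phi(i,j)+\eps N}.
\]
For such a point, submultiplicativity and \eqref{PP} with $D=\beta^{2\eps N}$ give
\begin{equation}\label{reg}
\|\M_{i,j}(\eta)\|\ge\beta^{\phi(i,j)-3\eps N},\qquad
\|\nabla\M_{i,j}(\eta+u)\|\lesssim\beta^{\phi(i,j)+3\eps N},
\end{equation}
for $|u|_{i,j}\le\frac12\beta^{-\eps N}$.

\begin{prop}\label{glue}
Almost surely, for every profile $\phi$, every $\eps>0$ and all large $N$, the $\eps$-regular points meet at least $\beta^{\Theta(n-m)-(L^*(\phi)+\eps)N}$ of the $[m,n]$-cells.
\end{prop}

\begin{proof}
It is enough to prove this with $C\eps$ in place of $\eps$, where $C$ depends on $\phi$. We use induction on the number of linear pieces.

\emph{One piece.} Let the slope be $\alpha=L'(q)$. In each cell choose a point $\eta$ where $\|\M_{m,n}\|$ is at least half of its supremum, and give it weight $\|\M_{m,n}(\eta)\|^q$. The total weight is $\approx\beta^{(\Theta+L(q))(n-m)}$.

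Let $\delta>0$. Apply \eqref{prod} to the windows $[m,i]$, $[i,j]$, $[j,n]$, and use \eqref{moments}. The points that violate the upper bound for $(i,j)$ have relative weight
\[
\lesssim\beta^{(j-i)(L(q+\delta)-L(q)-\delta\alpha)-\delta\eps N}.
\]
The points that violate the lower bound have relative weight
\[
\lesssim\beta^{(n-m)(L(q-\delta)-L(q)+\delta\alpha)-\delta\eps N}.
\]
Both are exponentially small when $\delta$ is small. Each remaining point has weight at most $\beta^{q\alpha(n-m)+q\eps N}$. Since $L^*(\alpha)=q\alpha-L(q)$, the count follows.

\emph{Joining two profiles.} Suppose that the statement holds for two adjacent parts of $\phi$, with windows $[m,l_0]$ and $[l_0,n]$. Let $\eta_1$ and $\eta_2$ be $\eps$-regular for these parts.

By the ergodic theorem, Lemma \ref{sep} holds at some level $l=l_0+o(N)$ in place of $0$, with $k$ and $\delta$ independent of $N$. Put
\[
l_-=\min(l,l_0)-k-p_0,\qquad l_+=\max(l,l_0)+k+p_0,\qquad G=\lceil5\eps N/\min\phi'\rceil.
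\]
Let $(b_1,a_1)$ and $(b_2,a_2)$ index the largest entries of $\M_{m,l_-}(\eta_1)$ and $\M_{l_+,n}(\eta_2)$. Extend $\ek_*$ to a path from $(l_-,b_1)$ to $(l_+,a_2)$. It occupies a rectangle $X\times Y\subset R_a^{(l)}$. Take a bump $\psi_1$ for $Y$ with margin $\beta^{l_--G}$, and a bump $\psi_2$ for $X$ with margin $\beta^{-l_+-G}$.

Consider the paths $\ek$ from $(m,a_1)$ to $(n,b_2)$. Make them bi-infinite by attaching the same two tails to all of them, and split the original path at level $l$ into $\ek_-$ and $\ek_+$. Let
\[
\Sigma=\sum_{\ek\text{ through }(l,a)}\psi_1(\yy(\Psi_l(\ek)))\,\psi_2(\xx(\Psi_l(\ek)))\,
\ex\bigl(-\eta_1(v(\ek_-))-\eta_2(v(\ek_+))\bigr).
\]
This is the product of a sum over $\ek_-$ and a sum over $\ek_+$. By Lemma \ref{smooth}, regularity and the choice of $G$, the modulus of each factor is $1+o(1)$ times that of the chosen entry. Hence
\begin{equation}\label{Sigma}
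|\Sigma|\gtrsim\beta^{\phi(m,n)-6\eps N}.
\end{equation}

Choose lifts such that $w=\eta_2-\eta_1$ has $|w|_l\le C$, and put $\eta=\eta_1+w^u=\eta_2-w^s$. Let $\chi_0$ be a smooth function on $H$, equal to $1$ on the $\delta$-ball about $z$ and supported in the $2\delta$-ball, for the norm $|\cdot|_l$. We take it to be a translate of a fixed function in the coordinates of level $l$. Let $\chi$ be the $H_\Z$-periodization of
\[
v\mapsto\chi_0(v)\,\psi_1(\yy(v))\,\psi_2(\xx(v))\,\ex(w(v)).
\]
By Lemma \ref{sep}(ii), $\chi(\Psi(\ek))$ vanishes unless $\ek$ passes through $(l,a)$, and then only the lift $\Psi_l(\ek)$ contributes. If moreover $\psi_1\psi_2\ne0$ there, then $\ek$ extends $\ek_*$, and $\chi_0=1$ by Lemma \ref{sep}(i).

Up to additive constants independent of $\ek$, we have $\Psi_l(\ek)=v(\ek_-)^u-v(\ek_+)^s$ and $\Psi_n(\ek)=v(\ek)^u$. Expanding $\chi$ in a Fourier series, we obtain
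\[
|\Sigma|=\Bigl|\sum_\ek\chi(\Psi(\ek))\ex(-\eta(v(\ek)))\Bigr|
\le\sum_{\xi\in H^*_\Z}|\widehat\chi(\xi)|\,\|\M_{m,n}(\eta-\xi^u)\|.
\]
The derivatives of $\chi$ of order $r$ are $\lesssim\beta^{rG}$ in the norm $|\cdot|_l$. So the terms with $|\xi|_l>\beta^{2G}$ are negligible. By \eqref{Sigma}, there is $\xi$ with $|\xi|_l\le\beta^{2G}$ such that $\eta'=\eta-\xi^u$ satisfies
\[
\|\M_{m,n}(\eta')\|\ge\beta^{\phi(m,n)-C\eps N}.
\]

Modulo $H_\Z^*$, we have $\eta'-\eta_1=(w-\xi)^u$ and $\eta'-\eta_2=-(w-\xi)^s$. Put $G'=(2G+2\eps N)/\theta$. By \eqref{hyp}, the first difference is $\lesssim\beta^{-2\eps N}$ at all levels below $l-G'$, and the second at all levels above $l+G'$. On these levels we use the regularity of $\eta_1$ and $\eta_2$, and between them we use the trivial bound. It follows that $\eta'$ is $C\eps$-regular.

Finally, the two differences are $\lesssim\beta^{2G}$ on the whole of $[m,l_0]$ and $[l_0,n]$, respectively. Therefore the cell of $\eta'$ determines the cells of $\eta_1$ and $\eta_2$ up to $\beta^{C\eps N}$ choices. The counts multiply, up to this factor.
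\end{proof}

\section{From the torus to the line of frequencies}

We now divide the levels into $K$ blocks of length $\Delta$, so that $N=K\Delta$, with $K$ fixed and $\Delta\to\infty$. We write $\mathcal H^t_\infty$ for Hausdorff content.

\begin{prop}\label{line}
Let $0\le\iota<1$ and $0<t<1-\iota$. There is $k_0$ such that the following holds for every $K>k_0+1$ and all sufficiently small $\kappa>0$.

For each $\Delta$ and each $k_0<i<K$, let $\mathcal W_i$ be a family, determined by $\Fk_{i\Delta}$, of at most $\beta^{\kappa\Delta}$ polynomials $w$ of type $(i\Delta,(i+1)\Delta,\beta^{\kappa\Delta})$ with
\[
0\le w\le\beta^{\iota\Delta},\qquad\int_\T w\le1.
\]
Let $J\not\ni0$ be a compact interval. Then almost surely, for all large $\Delta$ and every product $W=\prod w_i$, $w_i\in\mathcal W_i$, with $\int_\T W\ge\beta^{-\Delta/2}$, the measure
\[
d\nu=W(\om\yy)\,d\om\Big/\int_\T W
\]
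satisfies $\nu(J)\ge\frac34|J|$. Moreover, every Borel set $U\subset J$ with $\nu(U)\ge\frac14|J|$ has $\mathcal H^t_\infty(U)\ge c_0|J|^t$, where $c_0>0$ is an absolute constant.
\end{prop}

\begin{proof}
Fix $0<c\le1/(10g)$ with $(1-t)(1-c)>\iota$. The constants $C_0,C_1$ and $k_0$ below do not depend on $K$. We write $X\ll Y$ for $X\lesssim\beta^{C\kappa\Delta}Y$, where $C$ may depend on $K$. We take $\kappa$ so small that all such factors are below $\beta^{\Delta/2}$.

Set $w_i=1$ for $i\le k_0$, and $W_{j,k}=w_j\cdots w_{k-1}$. By \eqref{prod} and \eqref{band},
\begin{equation}\label{Wbounds}
[W_{j,k}]_{j\Delta,k\Delta}\ll1,\qquad[W_{j,k}^2]_{j\Delta,k\Delta}\ll\beta^{\iota(k-j)\Delta}.
\end{equation}
The frequencies $v'$ of $W_{j,k}$ satisfy
\begin{equation}\label{Wfreq}
|(v')^u|_{k\Delta}\lesssim\beta^{\kappa\Delta},\qquad|(v')^s|_{j\Delta}\lesssim\beta^{\kappa\Delta},\qquad|\yy(v')|\ll\beta^{k\Delta}.
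\end{equation}

\emph{Step 1: a telescoping sum.} Put $T_K=1$. For $k=K-1,\dots,k_0$, write $w_kT_{k+1}=T_k+E_k$, where $T_k$ collects the frequencies with $|v^u|_{k\Delta}\le\beta^{2\kappa\Delta}$. Then
\begin{equation}\label{tele}
W=W_{0,k}T_k+\sum_{k\le k'<K}W_{0,k'}E_{k'}.
\end{equation}
The frequencies of $T_k$ also satisfy $|v^s|_{k\Delta}\lesssim\beta^{\kappa\Delta}$, so their number is $\ll1$. The Fourier coefficients of $w_kT_{k+1}$ are at most $\sup|T_{k+1}|$. By induction, $\sup|T_k|\ll1$, and the coefficients of $E_k$ are $\ll1$. The frequencies of $E_k$ satisfy
\begin{equation}\label{high}
|v|_{k\Delta}\le\beta^{2\Delta},\qquad|v^u|_{k\Delta}>\beta^{2\kappa\Delta}.
\end{equation}

Since $w_{k_0}=1$, the frequencies of $T_{k_0}$ are among those of $T_{k_0+1}$. By \eqref{hyp}, their norms at level $\lfloor(k_0+\frac12)\Delta\rfloor$ are $\lesssim\beta^{(2\kappa-\theta/2)\Delta}$. They are lattice vectors, so they vanish. By \eqref{Wfreq} and \eqref{high}, each $W_{0,k}E_k$ has mean zero. Hence $T_{k_0}=\int_\T W$.

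In the next two steps fix $k\ge k_0$ and $v$ as in \eqref{high}. Put $F_i(\eta)=W_{i,k}(\eta)\ex(\eta(v))$, which has type $(i\Delta,k\Delta,2\beta^{2\Delta})$. There are $\ll\beta^{4g\Delta}$ choices of the $w_i$ and of a lattice vector with $|v|_{k\Delta}\le\beta^{2\Delta}$. We apply Markov's inequality with a factor $\beta^{(4g+1)\Delta}$. By the Borel--Cantelli lemma, the resulting bounds then hold almost surely, for large $\Delta$, for all choices at once.

\emph{Step 2: averaging along the direction $\yy$.} Let
\[
X_i=\sum_{V\in H_\Z:\ |\yy(V)|\le\beta^{(i+3)\Delta}}|\widehat F_i(V)|^2.
\]
We claim that
\begin{equation}\label{decay}
X_i\le\beta^{(C_1-(1-\iota)(k-i)/2)\Delta},\qquad 0\le i\le k.
\end{equation}
By \eqref{density}, the conditional probability of $|\widehat\yy_{i\Delta}(V)|\le\rho$, given $\Fk_{i\Delta}$, is at most $C\rho/|V|_{i\Delta}$. The possible functions $F_i$ are determined by $\Fk_{i\Delta}$. Taking $\rho=\beta^{4\Delta}$, we get
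\begin{equation}\label{marstrand}
X_i\le\beta^{(4g+5)\Delta}\sum_V\frac{|\widehat F_i(V)|^2}{|V|_{i\Delta}}.
\end{equation}
By \eqref{Wfreq}, \eqref{high} and \eqref{hyp}, every frequency of $F_i$ has $|V|_{i\Delta}\ge\beta^{\theta(k-i)\Delta}$. Group the frequencies according to the integer $r$ for which $\beta^{(r-i)\Delta}\le|V|_{i\Delta}<\beta^{(r-i+1)\Delta}$. Only values with $r-i>\theta(k-i)-1$ occur.

By Parseval's identity and \eqref{Wbounds}, the groups with $r\ge k$ contribute $\ll\beta^{-(1-\iota)(k-i)\Delta}$ to the sum in \eqref{marstrand}.

In a group with $r<k$ we have $|\yy(V)|\lesssim\beta^{(r+1)\Delta}$. Let $\widetilde F_r$ be the part of $F_r$ whose frequencies are counted in $X_r$. By \eqref{Wfreq}, the coefficients of $F_i=W_{i,r}F_r$ in this group equal those of $W_{i,r}\widetilde F_r$. By \eqref{prod}, \eqref{band} and \eqref{Wbounds}, the sum of their squares is at most
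\[
\int_\T W_{i,r}^2|\widetilde F_r|^2\ll\beta^{\iota(r-i)\Delta}\beta^{4g\Delta}X_r.
\]
Therefore, with $C_0=8g+6$,
\[
X_i\le\beta^{C_0\Delta}\max\Bigl(\beta^{-(1-\iota)(k-i)\Delta},\ \max_{i+\theta(k-i)-1<r<k}\beta^{-(1-\iota)(r-i)\Delta}X_r\Bigr).
\]
Choose $\ell$ with $(1-\iota)(\theta\ell-1)\ge2C_0$, and put $C_1=2\ell+1$. For $k-i\le\ell$, the claim \eqref{decay} follows from $X_i\ll\beta^{\iota(k-i)\Delta}$. For smaller $i$, it follows from the last display by downward induction.

\emph{Step 3: freezing the direction.} Step 2 concerns lines in the direction $\yy$ through a random point, whereas our line passes through the origin. Put $j=\lceil(1-c)k\rceil$. Let $b:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $z\in H^*$ define
\[
\Phi_z(\eta)=\sum_V\widehat F_j(V)\,b\bigl(\beta^{-(j+1)\Delta}z(V)\bigr)\ex(\eta(V)).
\]
Let $\Lambda^2$ be the right side of \eqref{decay} for $i=j$, and let $\mathcal G=\{z:\|\Phi_z\|_{L^2(\T)}\le\Lambda\}$. This set is determined by $\Fk_0$, and $\yy\in\mathcal G$ by Step 2.

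Let $J_1\not\ni0$ be a compact interval containing $J$ in its interior, and put $z(\eta)=\eta/\ar(\eta)$. By \eqref{density}, for a suitable constant $B$,
\begin{equation}\label{cond}
\mathbb E\Bigl[\mathbf 1_{\mathcal G}(\yy)\int_{J_1}|W_{0,j}\Phi_\yy|(\om\yy)\,d\om\Bigm|\Fk_0\Bigr]
\le C\int_{\mathcal U}W_{0,j}(\eta)|\Phi_{z(\eta)}(\eta)|\,d\eta,
\end{equation}
where $\mathcal U=\{\eta:|\eta|_0\le B,\ \ar(\eta)\in J_1,\ z(\eta)\in\mathcal G\}$.

Suppose that $\eta,\eta'\in\mathcal U$ lie in the same $[0,j\Delta]$-cell $Q\subset H^*$. Computing $\ar$ at level $j\Delta$ gives $|\ar(\eta-\eta')|\lesssim\beta^{-j\Delta}$. Hence $|z(\eta)-z(\eta')|_{j\Delta}\lesssim1$. The frequencies of $F_j$ have $|V|_{j\Delta}\lesssim\beta^{(k-j+2)\Delta}$, and its coefficients are $\ll1$. Thus, if $k_0$ is large,
\[
\sup|\Phi_{z(\eta)}-\Phi_{z(\eta')}|\ll\beta^{((2g+1)(k-j+2)-j)\Delta}\le\beta^{-k\Delta/2}.
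\]
So on $Q\cap\mathcal U$ we may replace $z(\eta)$ by a single $z_Q\in\mathcal G$, with this error. By \eqref{prod} and \eqref{band},
\[
\int_Q|\Phi_{z_Q}|\lesssim[\mathbf 1_Q]_{0,j\Delta}\,[\,|\Phi_{z_Q}|\,]_{j\Delta,k\Delta}\lesssim\beta^{-\Theta j\Delta}\beta^{4g\Delta}\Lambda.
\]
Multiply by $\sup_QW_{0,j}$ and sum over $Q$. Only boundedly many lattice translates of a cell meet $\mathcal U$. By \eqref{Wbounds}, the right side of \eqref{cond} is $\ll\beta^{4g\Delta}\Lambda+\beta^{-k\Delta/2}$. Since $k-j\ge ck_0-1$, Markov's inequality gives, for large $k_0$,
\begin{equation}\label{local}
\int_{J_1}|W_{0,j}\Phi_\yy|(\om\yy)\,d\om\le\beta^{-(4g+3)\Delta}.
\end{equation}

\emph{Step 4: the content estimate.} Let $\varrho\ge0$ be an even Schwartz function of integral one, positive on $[-1,1]$, with $\widehat\varrho$ supported in $[-1,1]$. Put $r_k=\beta^{-(1-c)k\Delta}$ and $\varrho_k(\om)=r_k^{-1}\varrho(\om/r_k)$.

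By \eqref{Wfreq}, the restrictions of $F_0=W_{0,j}F_j$ and of $W_{0,j}\Phi_\yy$ to the line have the same convolution with $\varrho_{k''}$, for every $k''\le k$. We apply \eqref{local} to each frequency of each $E_{k'}$ in \eqref{tele}. The contribution of $\R\setminus J_1$ to the convolutions on $J$ is smaller than any power of $\beta^{-\Delta}$. We obtain, on $J$ and for $k_0\le k\le K$,
\[
\nu*\varrho_k=g_k+\text{(an error of $L^1$ norm at most $\beta^{-\Delta/2}$)},
\]
where $g_{k_0}=1$ and $|g_k|\le\beta^{(\iota k+2)\Delta}$. The case $k=k_0$ gives $\nu(J)\ge\frac34|J|$ for large $\Delta$.

Cover $U$ by intervals $J_\mu\subset J$. If $A$ is a union of intervals of length at least $r_k$, then $\nu(A)\le C\int_A\nu*\varrho_k$ with an absolute $C$. So the intervals of length at least $r_{k_0}$ cover a $\nu$-mass of at most $o(1)+C|J|^{1-t}\sum|J_\mu|^t$.

For $k>k_0$, the intervals with length in $[r_k,r_{k-1})$ cover a mass of at most
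\[
o(1)+C\beta^{(\iota k+2)\Delta}r_{k-1}^{1-t}\sum|J_\mu|^t.
\]
If $k_0$ is large, the coefficient of the sum tends to zero, because $(1-t)(1-c)>\iota$. The intervals shorter than $r_K$ are treated in the same way, since the density of $\nu$ is at most $\beta^{(\iota K+1)\Delta}$. Adding these bounds gives $\sum|J_\mu|^t\ge c_0|J|^t$.
\end{proof}

\section{Conclusion of the proofs}

For $r_0>0$, consider the open set
\[
O(f,s,r_0)=\{\om:\ \sigma_f((\om-r,\om+r))>r^s\text{ for some }r<r_0\}.
\]

\begin{prop}\label{lower}
Let $\gamma_*<s<s_*$, $0<t<\Dk(s)$ and $r_0>0$, and let $J\not\ni0$ be a compact interval. Almost surely,
\[
\mathcal H^t_\infty(J\cap O(f,s,r_0))\ge c_0|J|^t
\]
for all $f$ in an open dense set of Lipschitz functions.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thmA}, \ref{thmB} and Corollary \ref{corC}, assuming Proposition \ref{lower}]
Keeping a single term in Proposition \ref{upper} proves Theorem \ref{thmA}(i). The same proposition shows that at most $\beta^{N(1+L(q)-q+qs/2)+o(N)}$ of the intervals $J'$ have mass above $\beta^{-sN}$. Covering by these intervals and their neighbours, with $s$ slightly increased, proves Theorem \ref{thmB}(i).

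We use the following result of Falconer \cite[Lemmas 1, 2 and 4]{Fal}. Let $0\le t<t_j<1$. Let $O_j\subset\R$ be open sets, and suppose that $\mathcal H^{t_j}_\infty(O_j\cap J)\ge c|J|^{t_j}$ for all dyadic intervals $J$, with some $c>0$. Then $\bigcap_jO_j$ has positive $t$-dimensional Hausdorff measure in every interval. (For $t=0$ this is Baire's theorem.)

Intersect the sets of Proposition \ref{lower} over rational $s,t,r_0$ and dyadic $J$. This gives a residual set of $f$. A dyadic interval with an endpoint at $0$ is handled by using its other half.

Let $s\in[\gamma_*,s_*)$. Take rationals $s_j\downarrow s$ and $t_j\in(\Dk(s),\Dk(s_j))$, and put $O_j=O(f,s_j,1/j)$. Then $\{\ld\le s\}$ has positive $\Dk(s)$-dimensional measure in every interval. Away from $0$, the set $\{\ld<s\}$ is null for this measure, by the upper bounds and the strict monotonicity of $\Dk$. This proves Theorem \ref{thmB}(ii). The case $s=\gamma_*$ gives Theorem \ref{thmA}(ii).

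By \cite{F22,BS21}, almost surely $\ld(f,\om)$ is bounded below by a positive constant, for all Lipschitz $f$ and $\om\ne0$. Hence $\gamma_*>0$.

For $q\le2$ we have $L(q)\ge q-1$. For $q\ge2$ we have $L(q)\ge\max(q/2,q-\Theta)$. Together these give $(1+L(q))/q\ge(1+\Theta)/(2\Theta)$, that is, $\gamma_*\le1-1/\Theta$. Since $\gamma_*>0$, they also show that the infimum is attained at some $q_c\ge2$.

For the corollary, Proposition \ref{upper} gives $\tau(p)\ge2p-1-L(2p)$. Monotonicity of $\ell^p$ norms then gives $\tau(p)\ge p\gamma_*$ for $2p\ge q_c$. Conversely, the covering argument above and Theorem \ref{thmB}(ii) give $\Dk(s)\le ps-\tau(p)$ for $s\in[\gamma_*,s_*)$, and hence also for $s=s_*$. Take $s=2-2L'(2p-)$ if $2p\le q_c$, and $s=\gamma_*$ otherwise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
\emph{The profile.} Choose $\alpha>1-s/2$ with $L^*(\alpha)<1-t$. Then $L'(0+)<\alpha<1$. Since the slopes of $L$ tend to $1$, we have $\alpha\in[L'(q-),L'(q+)]$ for some $q>0$. Take points of differentiability $q_-<q<q_+$, put $\alpha_\pm=L'(q_\pm)$, and write $\alpha=\rho\alpha_-+(1-\rho)\alpha_+$. If $q_\pm$ are close to $q$, then
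\[
\iota:=\rho L^*(\alpha_-)+(1-\rho)L^*(\alpha_+)<1-t.
\]
Take $k_0$ from Proposition \ref{line}. We then choose $K$ large, $\kappa$ small and $\eps$ small, in this order.

Put $m=(k_0+1)\Delta$ and $N=K\Delta$. Split each block between $m$ and $N$ into two parts, of relative lengths $\rho$ and $1-\rho$. Let $\phi$ have slope $\alpha_-$ on the first part and $\alpha_+$ on the second. We apply Section 5 with $\Delta$ as the scale parameter, so that the errors are $\eps\Delta$. The regular points meet at least $\beta^{(\Theta-\iota)(N-m)-\eps\Delta}$ of the $[m,N]$-cells.

\emph{The families $\mathcal W_i$.} The \emph{normalized matrix} of a part $[j,j']$ is $\beta^{-\phi(j,j')}\M_{j,j'}$. Put $\delta=\beta^{-(4K+2)\eps\Delta}$ and $r=\beta^{-\kappa\Delta/2}$. A \emph{label} is a pair of matrices whose entries are $\delta$ times Gaussian integers, and whose norms lie in $[\beta^{-4\eps\Delta},\beta^{2\eps\Delta}]$. There are at most $\beta^{\kappa\Delta}$ labels. A point \emph{matches} a label on a block if its two normalized matrices are within $2d\delta$ of those of the label.

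For a label and block $i$, let $E$ be the set of points whose entire $2r$-ball, for the norm $|\cdot|_{i\Delta,(i+1)\Delta}$, matches the label. By Chebyshev's inequality, \eqref{prod} and \eqref{moments},
\[
\operatorname{vol}E\lesssim\beta^{-\iota\Delta+5(q_-+q_+)\eps\Delta}.
\]
Let $\mathcal K\ge0$ be a Schwartz kernel of integral one, adapted to the ball of radius $r^2$ in this norm, with frequencies of norm at most $r^{-2}$. Put $w=\beta^{(\iota-\kappa)\Delta}\,\mathbf 1_E*\mathcal K$. Let $\mathcal W_i$ consist of those $w$ that have $\int w\le1$. For large $\Delta$ this includes all of them. These families satisfy the hypotheses of Proposition \ref{line}.

Round the normalized matrices of a regular point to obtain a label for each block. By \eqref{reg}, the $r$-ball about the point lies in the corresponding set $E$. Choose one regular point in each cell that contains one. Some sequence of labels is shared by a proportion $\beta^{-K\kappa\Delta}$ of these points. Let $W$ be the associated product.

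On the ball of $|\cdot|_{m,N}$-radius $r/2$ about each of these points, $W\gtrsim\beta^{\iota(N-m)-K\kappa\Delta}$. The balls have volume $\approx\beta^{-\Theta(N-m)-g\kappa\Delta}$ and overlap $\lesssim1$ times. Hence
\[
\int_\T W\gtrsim\beta^{-(2K+g+1)\kappa\Delta},
\]
and Proposition \ref{line} applies to $W$.

Put $U=\{\om\in J:W(\om\yy)\ge\beta^{-N}\}$. Then $\nu(U)\ge\frac23|J|$. If $\om\in U$, then each $w_i(\om\yy)\ge\beta^{-2N}$. By the decay of $\mathcal K$, the point $\om\yy$ is within $r$ of each set $E$, so it matches all the labels.

The product of the normalized matrices of $\om\yy$ therefore differs from that of a fixed regular point with these labels by $O(\delta\beta^{4K\eps\Delta})=O(\beta^{-2\eps\Delta})$. The latter product has norm at least $\beta^{-\eps\Delta}$. Consequently there is one pair $(b,a)$ such that, for all $\om\in U$ and $m\le i\le j\le N$,
\begin{equation}\label{final}
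|\M_{m,N}(\om\yy)(b,a)|\ge\beta^{\alpha(N-m)-\Delta},\qquad\|\M_{i,j}(\om\yy)\|\le\beta^{\alpha(j-i)+3\Delta}.
\end{equation}

\emph{A test function.} Put $m'=m+\lceil5\Delta/\alpha\rceil$. Let $f_\Delta=\psi_2(x)\psi_1(y)$ on $R_a^{(m)}$, and $f_\Delta=0$ elsewhere. Here $\psi_2$ is a bump with margin $\beta^{-m'}$ for the base, and $\psi_1$ is a fixed smooth function supported in $(0,1)$ with $\widehat\psi_1\ne0$ on $J$. Then $\|f_\Delta\|_L\lesssim\beta^{m'}$.

Let $R=h_b^{(N)}$ and $\om\in U$. By Lemma \ref{smooth} and \eqref{final}, for $p$ in the base of $R_b^{(N)}$,
\[
|S_R^p(f_\Delta,\om)|\ge c_J\beta^{\alpha(N-m)-\Delta}.
\]
Put $n'=N-\lceil(m+m'+5\Delta)/\alpha\rceil$. By Lemma \ref{birk} and \eqref{final}, twisted integrals of $f_\Delta$ over times at most $\beta^{n'}$ are $\lesssim\beta^{\alpha(N-m)-2\Delta}$. So the lower bound persists, with $c_J/2$, at all points of $R_b^{(N)}$ of height at most $\beta^{n'}$. These points form a set of area $\approx\beta^{n'-N}$. Thus $f_1=f_\Delta/\|f_\Delta\|_L$ satisfies
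\[
\|S_R(f_1,\om)\|_{L^2(M)}\ge\beta^{\alpha N-C_2\Delta},\qquad\om\in U,
\]
where $C_2$ depends only on $k_0$ and $\alpha$. We choose $K$ so large that $m'<n'$ and $\alpha K-C_2\ge(1-s/2)K+1$.

\emph{Openness and density.} If $\om\notin O(f,s,r_0)$, then \eqref{fejer} and $s<2$ give
\[
\|S_R(f,\om)\|_{L^2}^2\le C_sR^{2-s}+r_0^{-2}\|f\|_{L^2}^2.
\]
Fix a Lipschitz function $f_0$ and a number $\zeta>0$. For large $\Delta$, the triangle inequality shows that every $\om\in U$ belongs to $O(f_0+\zeta f_1,s,r_0)$ or to $O(f_0-\zeta f_1,s,r_0)$. For one of the two signs, this open set contains a compact set $U'\subset J$ with $\nu(U')\ge\frac14|J|$. By Proposition \ref{line}, $\mathcal H^t_\infty(U')\ge c_0|J|^t$.

The condition $\om\in O(f,s,r_0)$ is open in the pair $(f,\om)$. Hence $U'\subset O(f,s,r_0)$ for all $f$ near the chosen function $f_0\pm\zeta f_1$. Since $f_0$ and $\zeta$ were arbitrary, the proof is complete.
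\end{proof}

\end{document}
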